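\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[cm]{fullpage}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newtheorem{q}[theo]{Question}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\oo}{\omega}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Vol}{\operatorname{Vol}}

\title{\bf\Large Collapse of K\"ahler manifolds and stability of K\"ahler-Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\emph{Abstract.} We remove the volume hypothesis from Cheeger's finiteness theorem for all manifolds homotopy equivalent to compact K\"ahler manifolds. On such a manifold, any collapse with bounded curvature and diameter can be undone by enlarging the metric. As an application, we obtain the convergence of K\"ahler-Ricci flow from almost K\"ahler-Einstein metrics of bounded curvature and diameter, including collapsed ones.

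\section{Introduction}

\subsection{The motivation}

In their study of the stability of K\"ahler-Ricci flow, Chen and Li record the following problem of X.~X. Chen \cite[Question 1.3]{CL}.

\begin{q}\label{q1}
If a compact K\"ahler manifold is almost Einstein in a natural sense, must the K\"ahler-Ricci flow tend to a K\"ahler-Einstein metric, possibly for another complex structure?
\end{q}

In \cite{CL}, ``almost Einstein'' means bounded curvature and small Calabi energy. The K\"ahler class there is $2\pi c_1>0$, so the volume is bounded below. In that class the flow near a K\"ahler-Einstein metric is now understood, by the work of Tian-Zhu \cite{TZ} and Sun-Wang \cite{SW}.

When the Einstein constant is allowed to be small, the volume may tend to zero. There is then no limit manifold of the same dimension on which to perturb, and it is not even clear that $c_1$ has a sign. Thus Question \ref{q1} leads to a more basic one.

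\begin{q}\label{q2}
How much can be lost when K\"ahler manifolds collapse with bounded curvature and diameter? Can they run through infinitely many topological types?
\end{q}

For general manifolds a great deal is lost. There are infinitely many almost flat manifolds in each dimension $\ge3$, which shows that Cheeger's finiteness theorem \cite{Ch,Pe} needs its lower volume bound. We will show that nothing of this kind happens on K\"ahler manifolds, even for metrics which are not K\"ahler.

\subsection{On the collapse of K\"ahler manifolds}

All manifolds are closed and connected unless stated otherwise. We say that $M$ is of \emph{K\"ahler type} if it is homotopy equivalent to a compact K\"ahler manifold. Our main result is the following.

\begin{theo}\label{main1}
For any $n$ and $D$ there is a constant $C(n,D)$ with the following property. Let $M^{2n}$ be of K\"ahler type, and let $g$ be any Riemannian metric on $M$ with
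\begin{equation}\label{class}
|\sec(g)|\le1,\qquad \diam(g)\le D .
\end{equation}
Then $M$ carries a Riemannian metric $g'$ such that
$$g'\ge g,\qquad |\sec(g')|\le C,\qquad \diam(g')\le C,\qquad \operatorname{inj}(g')\ge C^{-1}.$$
\end{theo}

The last three inequalities control the topology. The first one transfers information back to the collapsed metric.

\begin{theo}\label{main2}
Fix $n$ and $D$.
\begin{enumerate}
\item Up to diffeomorphism, only finitely many $2n$-manifolds of K\"ahler type admit a metric satisfying \eqref{class}.
\item There is $c(n,D)>0$ such that, for any such manifold and metric, every closed form $\beta$ representing a non-zero integral class in $H^*(M,\RR)$ satisfies
$$\frac1{\Vol(g)}\int_M|\beta|^2\,dV_g\ge c .$$
\end{enumerate}
\end{theo}

\begin{rem}\rm
No assumption is made on the volume or on the fundamental group, and collapse does occur, for instance on any product with a torus. The hypotheses are close to optimal.
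\begin{itemize}
\item The Kodaira-Thurston nilmanifolds form an infinite family of almost flat manifolds which are both symplectic and complex. So neither property can replace ``K\"ahler type''.
\item The projective manifolds $\mathbb P(\mathcal O\oplus\mathcal O(k))\to\mathbb{CP}^2$ have Riemannian metrics with $\sec\ge0$ and diameter $1$. So the upper curvature bound is needed.
\item The circle bundles over $S^2\times S^2$ with Euler class $(1,k)$ collapse with bounded curvature and diameter, and the generator of $H^2$ has a representative of size $O(1/k)$. So part 2 fails for general manifolds.
\end{itemize}
\end{rem}

\begin{rem}\rm
Earlier finiteness theorems under \eqref{class} restrict the fundamental group. Petrunin-Tuschmann \cite{PT} and Fang-Rong \cite{FR1} treat simply connected manifolds with finite $\pi_2$, and Tuschmann \cite{Tu} treats simply connected manifolds of dimension less than $7$. A simply connected symplectic manifold cannot collapse under \eqref{class}, since a torus action on it has a fixed point; see \cite{FR2,Ro} for this circle of ideas. Rong-Yao \cite{RY} treat fundamental groups without normal abelian subgroups. For K\"ahler metrics, Dai-Liu \cite{DL} recently proved finiteness of deformation classes under a lower Ricci bound and a diameter bound, but they assume a lower volume bound.
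\end{rem}

\subsection{On the convergence of K\"ahler-Ricci flow}

By Theorem \ref{main2}, the first Chern class cannot be small unless it vanishes.

\begin{cor}\label{cor}
For any $n\ge2$, $\Lambda$ and $D$ there is $\epsilon>0$ such that the following holds. If $(M,\oo)$ is a compact K\"ahler manifold of dimension $n$ with $|Rm|\le\Lambda$, $\diam\le D$ and
$$\big|c_1\cdot[\oo]^{n-1}\big|+\big|c_1^2\cdot[\oo]^{n-2}\big|\le\epsilon\,[\oo]^n,$$
then $c_1=0$ in $H^2(M,\RR)$.
\end{cor}

We also obtain an answer to Question \ref{q1}, for the notion of almost Einstein metric used in \cite{CL} and for an arbitrary Einstein constant.

\begin{theo}\label{main3}
For any $n,\Lambda,D$ and $\delta>0$ there is $\epsilon>0$ with the following property. Let $(M,\oo)$ be a compact K\"ahler manifold of dimension $n$ and volume $V$ such that, for some $\lambda\in\RR$,
$$|Rm|\le\Lambda,\qquad \diam\le D,\qquad \frac1V\int_M|Ric-\lambda\oo|^2\,dV\le\epsilon .$$
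Then one of the following holds.
\begin{enumerate}
\item $c_1=0$. The K\"ahler-Ricci flow starting at $\oo$ satisfies $e^{-\delta}\oo\le\oo(t)\le e^{\delta}\oo$ for all $t$, and converges exponentially to a Ricci-flat metric.
\item $c_1<0$. The normalized flow converges to a K\"ahler-Einstein metric.
\item $c_1>0$. If $[\oo]$ is proportional to $c_1$, the normalized flow converges modulo diffeomorphisms to a K\"ahler-Einstein metric, possibly for another complex structure.
\end{enumerate}
\end{theo}

\begin{rem}\rm
The new content of Theorem \ref{main3} is the collapsed case. Once the sign of $c_1$ is known, the convergence in 2 and 3 comes from \cite{Cao,TZh,SW}. Naber-Tian \cite{NT} described the Gromov-Hausdorff limits of almost Ricci-flat metrics of bounded curvature; our conclusions concern the manifolds themselves. We do not know whether the bound on $|Rm|$ can be weakened to a Ricci bound. We also do not prove finiteness of complex deformation classes, since the metric $g'$ need not be K\"ahler.
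\end{rem}

Here is the idea of the proof of Theorem \ref{main1}. By the theory of Fukaya and Cheeger-Fukaya-Gromov, a collapsed manifold carries a local action of a very small torus, twisted by a monodromy representation which may be infinite. We show that this action has no equivariant moment map. For this we use a variant of the polarized structures of Cheeger-Rong \cite{CR}.

The hard Lefschetz theorem with local coefficients then gives a closed twisted $1$-form $\theta$ with a non-zero period on a short loop. For an ordinary circle action, this use of hard Lefschetz goes back to Blanchard \cite{Bl} and Ono \cite{On}.

After a suitable normalization, $\theta$ is locally the differential of a submersion with uniform bounds. Hence the metric can be stretched along $\theta$ by any amount with bounded curvature. We stretch until a new direction appears in the Gromov-Hausdorff limit, and we repeat this at most $2n$ times.

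\section{Preliminaries}

The K\"ahler hypothesis enters the proof of Theorem \ref{main1} only through the following result of Corlette \cite{Co} and Simpson \cite[Section 2]{Si}. It is stated there for K\"ahler manifolds, and it is clearly homotopy invariant.

\begin{theo}\label{HL}
Let $M^{2n}$ be of K\"ahler type. There is a class $[\oo]\in H^2(M,\RR)$ with $[\oo]^n\ne0$ such that, for every semisimple real local system $E$, the map
$$[\oo]^{n-1}\cup\ :\ H^1(M,E)\to H^{2n-1}(M,E)$$
is an isomorphism.
\end{theo}

Note that a finite cover of a manifold of K\"ahler type is again of K\"ahler type.

We call a sequence $(M_i,g_i)$ of manifolds of a fixed dimension $m$ \emph{regular} if the diameters are bounded and, for each $k\ge0$, $|\nabla^kRm|$ is bounded independently of $i$. No bound on the injectivity radius is required. Local estimates are always made after pulling back by the exponential map to a tangent ball of fixed radius. Constants $C,c>0$ may depend on the sequence, but not on $i$.

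A regular sequence has a subsequence converging to a compact Alexandrov space $X$. If $\dim X=m$, the volumes, and hence the injectivity radii, are bounded below. Otherwise we use the equivariant fibration theorem; see \cite{Fu}, \cite[Sections 2--4 and Appendix 1]{CFG}, and also \cite[Sections 3--4]{NT}.

\begin{theo}\label{CFG}
Let $(M_i,g_i)$ be a regular sequence of oriented $m$-manifolds converging to $X$ with $\dim X<m$. Let $G=SO(m)$, and let $p_i:F_i\to M_i$ be the oriented frame bundle. After passing to a subsequence and replacing $g_i$ by a regular sequence of metrics within a factor $1+o(1)$ of $g_i$, the following hold.
\begin{enumerate}
\item The $F_i$ carry $G$-invariant metrics, forming a regular sequence, for which $p_i$ is a Riemannian submersion. The vector field on $F_i$ generated by $\xi\in\fg$ has length between $c|\xi|$ and $C|\xi|$.
\item There are a closed Riemannian $G$-manifold $Y$ with $Y/G=X$ and $G$-equivariant fibre bundles $f_i:F_i\to Y$. The fibres have intrinsic diameter at most $\delta_i\to0$, and $df_i$ is uniformly bi-Lipschitz on the horizontal spaces. All covariant derivatives of $df_i$ and $dp_i$ are bounded uniformly in $i$.
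\item Over a small ball $B\subset Y$ we have $f_i^{-1}(B)\cong B\times(\Gamma_i\backslash N_i)$, where $\Gamma_i$ is a lattice in a simply connected nilpotent group $N_i\ne1$. The left translations of $N_i$ act isometrically on $B\times N_i$. The resulting local Killing fields form a locally constant sheaf on $F_i$, and they commute with the fields generated by $\fg$.
\end{enumerate}
\end{theo}

From now on, ``fibre'' and ``vertical'' refer to $f_i$. The fibres have bounded second fundamental form, and this has two consequences.

\medskip\noindent
{\bf (F1)} Horizontal transport along a path of length $\ell$ in $Y$ is an $e^{C\ell}$-bi-Lipschitz diffeomorphism between the fibres.

\medskip\noindent
{\bf (F2)} The structure constants of $N_i$ in an orthonormal left-invariant frame of a fibre are bounded. Indeed, the fibres have bounded curvature, and the scalar curvature of a left-invariant metric on a nilpotent group is $-\frac14|[\cdot,\cdot]|^2$. In particular $d(1,\exp v)\ge c\min(1,|v|)$ in $N_i$.

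\medskip
Finally we record an interpolation inequality. Let $E$ be a tensor on a member of a regular sequence, with uniform bounds on all its covariant derivatives. Then for some $\kappa>0$,
\begin{equation}\label{interp}
\sup\big(|E|+|\nabla E|+|\nabla^2E|\big)\le C\Big(\frac1{\Vol}\int|E|^2\Big)^{\kappa}.
\end{equation}
For $|E|$ this follows from the Lipschitz bound and the Bishop-Gromov inequality. For the derivatives it then follows by interpolation on tangent balls.

\section{Estimates}\label{sec3}

In this section $(M_i,g_i)$ is a sequence as in Theorem \ref{CFG}, and each $M_i$ is of K\"ahler type. We pass to subsequences freely.

\subsection{The shortest central lattice}

The centres of the groups $\Gamma_i$ form a local system of lattices $\Lambda_i$ on $Y$, and $\Lambda_i\otimes\RR$ is the centre of the Lie algebra of $N_i$. Over a ball $B$, the torus $(\Lambda_i\otimes\RR)/\Lambda_i$ acts freely and isometrically on $f_i^{-1}(B)$.

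For $v\in\Lambda_{i,y}\otimes\RR$, let $|v|_i$ be the length of the corresponding Killing field, which is constant on the fibre over $y$. These fields commute with horizontal lifts. So by (F1), parallel transport along a path of length $\ell$ changes $|v|_i$ by a factor of at most $e^{C\ell}$.

\begin{lem}\label{lattice}
There are a non-zero local system of lattices $L$ on $Y$, independent of $i$, and embeddings $L\subset\Lambda_i$ with torsion-free quotient, such that $L\otimes\QQ$ is irreducible and $|v|_i\to0$ for each $y\in Y$ and each $v\in L_y$.
\end{lem}

\begin{proof}
Fix $y_0\in Y$, and let $\ell_1\le\ell_2\le\cdots$ be the successive minima of $\Lambda_{i,y_0}$. The group $\Gamma_i$ is generated by loops of length at most $3\delta_i$. The last non-trivial term of its lower central series contains a non-trivial iterated commutator of these generators. This is a central element represented by a loop of length at most $C\delta_i$. Hence $\ell_1\to0$ by (F2).

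We may assume that $\ell_r/\ell_1$ is bounded, and that either $\ell_{r+1}/\ell_1\to\infty$ or $r$ is the rank of $\Lambda_i$. Let $\Lambda_i'$ be the saturated sublattice spanned rationally by the vectors of length at most $\ell_r$. It has a reduced basis $e_1,\dots,e_r$, for which
$$c\,\ell_1|t|\le\Big|\sum t_je_j\Big|_i\le C\ell_1|t|,\qquad t\in\RR^r.$$
The monodromies along a fixed finite symmetric generating set of $\pi_1(Y,y_0)$ change lengths by a bounded factor. For large $i$ they therefore preserve $\Lambda_i'$, and they are given in this basis by bounded integer matrices. Along a subsequence these matrices are constant. Take a minimal non-zero invariant subspace of $\QQ^r$, and let $L$ be its intersection with $\ZZ^r$.
\end{proof}

The connected group $G$ acts on $\Lambda_i$, hence on $L$. So $f_i^*L$ descends to a local system on $M_i$, which we still call $L$. Since $L\otimes\QQ$ is irreducible, $L\otimes\RR$ is semisimple.

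Let $\Pi_0\subset GL(L_{y_0})$ be the monodromy group, and let $\hat Y,\hat F_i,\hat M_i$ be the corresponding Galois covers. Put $\ft=L_{y_0}\otimes\RR$ and $T=\ft/L_{y_0}$. The torus $T$ acts freely on $\hat F_i$ and commutes with $G$. Thus $T\rtimes\Pi_0$ acts isometrically on $\hat M_i=\hat F_i/G$. We identify $v\in\ft$ with the vector fields it generates.

Let $\Pi\subset\Pi_0$ be the normal subgroup of finite index which acts trivially modulo $3$. Recall Minkowski's lemma: an integer matrix of finite order which is congruent to $1$ modulo $3$ is the identity. In particular $\Pi$ is torsion-free. Since the $T$-orbits are compact, $\Pi$ acts freely and properly discontinuously on $\hat M_i/T$. The quotient $Q_i=\hat M_i/(T\rtimes\Pi)$ is compact.

\subsection{The isotropy algebras}

For $x\in\hat M_i$ put $\fh_x=\{v\in\ft\mid v(x)=0\}$. This is a rational subspace of $\ft$, and $\fh_{x'}\subset\fh_x$ for $x'$ near $x$. A \emph{stratum} is a connected component $S$ of a set on which $\dim\fh_x$ has a given value. It is a $T$-invariant submanifold on which $\fh_x$ is constant. We write $\fh_S$ for this subspace and $d_S$ for its dimension. Let $\Pi_S\subset\Pi$ be the stabilizer of $S$, and let $\ft^{\Pi_S}$ be the space of its fixed vectors.

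The next lemma is the step in which the shortness of $L$ is used.

\begin{lem}\label{isotropy}
For large $i$ there are finitely many strata modulo $\Pi$, and every stratum with $d_S>0$ satisfies
$$\fh_S\subset\ft^{\Pi_S},\qquad \dim\ft^{\Pi_S}\ge d_S+1 .$$
\end{lem}

\begin{proof}
We first show that the groups $\Pi_S$ may be assumed independent of $i$. Let $y\in\hat Y$, and let $\xi$ lie in its isotropy algebra $\fg_y\subset\fg$. The field generated by $\xi$ is tangent to the fibre over $y$ and commutes with the right-invariant fields, so it is left-invariant. It is also a Killing field, so its adjoint action is both skew-symmetric and nilpotent, hence zero. This defines an injective linear map
$$c_y:\fg_y\to\Lambda_{i,y}\otimes\RR .$$
If $q$ lies in the fibre over $y$ and $x$ is its image in $\hat M_i$, then $\fh_x=c_y(\fg_y)\cap\ft$. Hence $\dim\fh_x$ is a $G$-invariant function $d_i(y)$ of $y$ alone, and this function descends to $Y$.

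The elements $\xi\in\fg_y$ with $\exp\xi=1$ span $\fg_y$, and $c_y$ maps them into $\Lambda_i$. So $c_y$ is parallel along any path on which $\fg_y$ is constant. By the slice theorem, $d_i$ is therefore constant on each component of the sets $\{y\in Y\mid\dim\fg_y=\mathrm{const}\}$. There are finitely many such components. Hence we may assume that $d_i=d$ is independent of $i$.

Both $G$ and the fibres are connected. So the strata of $\hat M_i$ correspond $\Pi$-equivariantly to the components $Z\subset\hat Y$ of the level sets of $d$. These components and their stabilizers do not depend on $i$, and there are finitely many of them modulo $\Pi$.

Now let $S$ be the stratum corresponding to $Z$, and suppose $d_S>0$. For $v\in\fh_S$ and $q\in\hat F_i$ over $S$, write $v(q)=\xi(q)$ with $\xi\in\fg$. If $v$ is a non-zero lattice vector, then $\xi\ne0$ and $\exp\xi=1$, because $T$ and $G$ commute and act freely on $\hat F_i$. The lengths of such elements $\xi$ form a discrete set. Hence $|\xi|$ is independent of $q$, and
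\begin{equation}\label{long}
|v|_i\ge c|\xi|\ge c'>0\qquad\text{at every point of }Z .
\end{equation}
It follows that $v\mapsto|\xi|$ is a $\Pi_S$-invariant Euclidean norm on $\fh_S$. So $\Pi_S$ acts on the saturated lattice $\fh_S\cap L_{y_0}$ through a finite group. By Minkowski's lemma it acts trivially, that is, $\fh_S\subset\ft^{\Pi_S}$.

The subspace $\ft^{\Pi_S}$ is rational, non-zero and independent of $i$. Fix a non-zero lattice vector $v$ in it and a point of $Z$. At this point $|v|_i\to0$ by Lemma \ref{lattice}. By \eqref{long}, $v\notin\fh_S$ for large $i$. Since there are finitely many $Z$ modulo $\Pi$, the lemma follows.
\end{proof}

\subsection{A partial connection}

In this subsection and the next we fix a large $i$ and drop it from the notation. For forms on $\hat M$, ``invariant'' refers to $T$ and ``equivariant'' refers to $\Pi$.

\begin{lem}\label{polar}
There is an invariant and equivariant $\ft$-valued $1$-form $\alpha$ on $\hat M$ with the following property. For each $x\in\hat M$ there is $v\in\ft$ such that $v(x)\ne0$ and $\alpha(v)=v$ in a neighborhood of $x$.
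\end{lem}

\begin{proof}
For $x$ in a stratum $S$, consider the radii $r\le1$ such that all $z\in B(x,r)$ satisfy $\fh_z\subset\fh_S$, with equality only if $z\in S$. Let $r(x)>0$ be their supremum, and put
$$U_S=\bigcup_{x\in S}B\big(x,r(x)/2\big).$$
These open sets are invariant, they cover $\hat M$, and $\gamma U_S=U_{\gamma S}$ for $\gamma\in\Pi$. By the triangle inequality, $U_S\cap U_{S'}=\emptyset$ whenever $S\ne S'$ and $d_S=d_{S'}$. Choose a partition of unity on $Q$ subordinate to the images of the $U_S$. It lifts to a locally finite, invariant and equivariant partition of unity $\{\chi_S\}$, with supports $C_S\subset U_S$.

Next we attach a subspace $P_S\subset\ft$ to each stratum, in such a way that $P_{\gamma S}=\gamma P_S$. If $d_S=0$, put $P_S=\ft$. If $d_S>0$, put $P_S=\RR v_S$, where the vectors $v_S\in\ft^{\Pi_S}$ are chosen in order of increasing $d_S$, one $\Pi$-orbit of strata at a time. We require $v_S$ to lie outside $\fh_S$, and outside every subspace
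$$\fh_{S_k}+\operatorname{span}(v_{S_1},\dots,v_{S_k}),\qquad d_S>d_{S_1}>\dots>d_{S_k}>0 .$$
There are countably many such subspaces, and each has dimension at most $d_{S_k}+k\le d_S$. So the choice is possible by Lemma \ref{isotropy}. Since $v_S$ is fixed by $\Pi_S$, the rule $v_{\gamma S}=\gamma v_S$ is well defined.

For $x\in\hat M$, let $P_x$ be the sum of the $P_S$ with $x\in C_S$. We claim that
\begin{equation}\label{transv}
P_x\cap\fh_x=0 .
\end{equation}
The strata in question can be listed as $S_0,\dots,S_k$ with $d_{S_0}>\dots>d_{S_k}$, and $\fh_x\subset\fh_{S_k}$. If $d_{S_k}=0$, the claim is clear. Otherwise $v_{S_0},\dots,v_{S_k}$ are linearly independent modulo $\fh_{S_k}$ by construction. This proves \eqref{transv}.

Consider the following condition on a $\ft$-valued $1$-form $\alpha$ at a point $z$:
\begin{equation}\label{cond}
\alpha_z(v)=v\quad\text{for all }v\in P_S,\ \text{ whenever }z\in C_S .
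\end{equation}
A small invariant neighborhood of an orbit $Tx$ meets only those $C_S$ which contain $x$. By \eqref{transv}, $P_x$ injects into the tangent spaces on such a neighborhood. Orthogonal projection onto its image gives an invariant solution of \eqref{cond} there. We take the neighborhood disjoint from its $\Pi$-translates and extend the solution equivariantly.

Condition \eqref{cond} is convex, so these local solutions can be patched by a partition of unity on $Q$. Given $x$, choose $S$ with $\chi_S(x)>0$. Then any non-zero $v\in P_S$ has the required property, by \eqref{transv} and \eqref{cond}.
\end{proof}

\subsection{A closed form which detects short loops}

\begin{prop}\label{period}
For large $i$ there is a class in $H^1(M_i,L\otimes\RR)$ whose pull-back to $F_i$ has non-zero restriction to the fibres.
\end{prop}

\begin{proof}
Let $M'=\hat M/\Pi$. This is a finite cover of $M$, hence of K\"ahler type. The representations $\ft$ and $\ft^*$ of $\Pi$ are semisimple, since $\Pi$ is normal of finite index in $\Pi_0$.

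The cohomology of $M'$ with coefficients in a representation of $\Pi$ is computed by equivariant forms on $\hat M$. It is also computed by those which are in addition invariant. Indeed, this is true over small open subsets of $Q$ because $T$ is compact and connected, and the general case follows by the Mayer-Vietoris argument.

Let $\oo$ be an invariant representative of the class given by Theorem \ref{HL} on $M'$. Define a $\ft^*$-valued $1$-form $\phi$ by $\langle\phi,v\rangle=\iota_v\oo$. It is closed, invariant and equivariant.

We claim that $[\phi]\ne0$ in $H^1(M',\ft^*)$. Otherwise $\phi=d\mu$ for an invariant and equivariant map $\mu:\hat M\to\ft^*$. With $\alpha$ as in Lemma \ref{polar}, the form
$$\oo'=\oo+d\langle\mu,\alpha\rangle$$
descends to $M'$ and is cohomologous to $\oo$. By Cartan's formula,
$$\iota_v\oo'=d\langle\mu,\,v-\alpha(v)\rangle,\qquad v\in\ft .$$
By Lemma \ref{polar}, $\oo'$ has a non-trivial kernel at every point. Thus $\oo'^n=0$, which contradicts $[\oo]^n\ne0$.

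By Theorem \ref{HL} and Poincar\'e duality, there is a closed, invariant and equivariant $\ft$-valued $1$-form $\vartheta$ such that
$$\sum_j\int_{M'}\vartheta^j\wedge\iota_{v_j}\oo\wedge\oo^{n-1}\ne0 .$$
Here $\{v_j\}$ is a basis of $\ft$ and $\vartheta=\sum\vartheta^jv_j$. Since $\vartheta$ is closed and invariant, $\vartheta(v)=Av$ for a constant endomorphism $A$ of $\ft$. The forms $\vartheta^j\wedge\oo^n$ vanish for reasons of degree. Contracting with $v_j$ and summing, we get
$$(\operatorname{tr}A)\,\oo^n=n\sum_j\vartheta^j\wedge\iota_{v_j}\oo\wedge\oo^{n-1}.$$
Hence $\operatorname{tr}A\ne0$.

Now average $\vartheta$ over the finite group $\Pi_0/\Pi$. This replaces $A$ by an average of its conjugates, and so keeps the trace. We obtain a closed $L\otimes\RR$-valued form on $M$ with $A\ne0$. For a lattice vector $v$, the period of its pull-back on the vertical loop $t\mapsto\exp(tv)q$ is $Av$. This is non-zero for some $v$.
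\end{proof}

\subsection{The harmonic representative}

Proposition \ref{period} gives no control on the size of the period. We obtain such control by making a better choice of the class.

Decompose $L\otimes\RR$ into irreducible real local systems. Along a subsequence, one fixed summand $W$ has the property that
$$K_i=\{a\in H^1(M_i,W)\mid p_i^*a\text{ restricts to zero on the fibres}\}$$
is a proper subspace of $H^1(M_i,W)$. Fix a $G$-invariant, not necessarily flat, bundle metric $h$ on $W\to Y$. It induces bundle metrics on $W\to M_i$, all of whose derivatives with respect to the flat connection are uniformly bounded.

Let $\theta_i$ be a $W$-valued harmonic $1$-form on $M_i$ which is $L^2$-orthogonal to the harmonic forms representing $K_i$, normalized by
$$\sup_{M_i}|\theta_i|=1 .$$
By local elliptic estimates, all covariant derivatives of $\theta_i$ are uniformly bounded. Put $\eta_i=p_i^*\theta_i$.

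\begin{prop}\label{surj}
Along a subsequence, there is $c>0$ such that, at every point of $F_i$, the image under $\eta_i$ of the unit ball of the vertical space contains the ball of radius $c$ in $W$.
\end{prop}

\begin{proof}
By Nomizu's theorem \cite{No}, the restriction of $\eta_i$ to a fibre is cohomologous to a unique left-invariant form $\bar\eta_i$. A left-invariant vector field $E$ preserves the volume of the fibre. So $\bar\eta_i(E)$ is the mean value of $\eta_i(E)$, and also of any cohomologous form evaluated on $E$. By (F2) and the derivative bounds,
\begin{equation}\label{mean}
\big|\eta_i|_{\rm fibre}-\bar\eta_i\big|\le C\delta_i .
\end{equation}
Define seminorms $\nu_i$ on the spaces $W_y^*$ by $\nu_i(w)=|w\circ\bar\eta_i|$. They are uniformly bounded. By the description as a mean value, $\nu_i(w)$ is the least sup norm of a closed form on the fibre in the class of $w\circ\eta_i$. Since $\eta_i$ is closed, (F1) shows that flat transport along a path of length $\ell$ changes $\nu_i$ by a factor of at most $e^{C\ell}$.

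We may assume that $\nu_i$ converges at $y_0$ to a seminorm $\nu$. The kernel of $\nu$ is invariant under monodromy, and $W^*$ is irreducible. So either $\nu$ is a norm or $\nu=0$. In the first case $\nu_i(w)\ge c|w|$ at all points of $Y$, and the proposition follows from \eqref{mean} by duality.

Suppose that $\nu=0$. By \eqref{mean}, the vertical part of $\eta_i$ tends to zero uniformly. On a coordinate ball of $Y$, let $Z_a^i$ be the horizontal lifts of the coordinate fields. The functions $\eta_i(Z_a^i)$, and their iterated derivatives along the $Z_b^i$, are bounded and Lipschitz uniformly in $i$. Their oscillation on the fibres therefore tends to zero. By the Arzel\`a-Ascoli theorem there is a smooth $W$-valued $1$-form $\beta$ on $Y$ such that, along a subsequence,
$$\sup|\eta_i-f_i^*\beta|\to0,$$
and the horizontal derivatives converge as well.

The brackets $[Z_a^i,Z_b^i]$ are vertical and bounded, so $d\eta_i=0$ gives $d\beta=0$. The form $\eta_i$ vanishes on the fields generated by $\fg$, so $\beta$ does too. Therefore $f_i^*\beta$ descends to a closed form $\zeta_i$ on $M_i$, with $[\zeta_i]\in K_i$ and $\sup|\theta_i-\zeta_i|\to0$.

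By its choice, $\theta_i$ is orthogonal to $\zeta_i$. Hence
$$\frac1{\Vol}\int_{M_i}|\theta_i|^2=\frac1{\Vol}\int_{M_i}\langle\theta_i,\theta_i-\zeta_i\rangle\to0 .$$
By \eqref{interp}, this contradicts $\sup|\theta_i|=1$.
\end{proof}

\section{Proof of Theorem \ref{main1}}

The theorem follows by iterating the next statement.

\begin{prop}\label{stretch}
Let $(M_i,g_i)$ be a regular sequence of $2n$-manifolds of K\"ahler type, converging to a space $X$ of dimension $k<2n$. Then, along a subsequence, there are metrics $g_i'\ge g_i$ which form a regular sequence and converge to a space of dimension at least $k+1$.
\end{prop}

\begin{proof}
We may work with the metrics given by Theorem \ref{CFG}, and multiply the resulting metrics by $2$ at the end. With $\theta_i$ and $h$ as in Section \ref{sec3}, put
$$g_{i,\lambda}=g_i+\lambda^2h(\theta_i,\theta_i),\qquad\lambda\ge0 .$$

\medskip
\textbf{STEP 1}. We show that the curvature of $g_{i,\lambda}$ and all its covariant derivatives are bounded independently of $i$ and $\lambda$.

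On a tangent ball of $(M_i,g_i)$ of fixed radius, $W$ is trivial and $\theta_i=ds$ for a vector-valued function $s$. All derivatives of $s$ are uniformly bounded, and $ds$ is uniformly surjective by Proposition \ref{surj}. On a smaller ball of fixed radius we can therefore complete $s$ to coordinates $(s,z)$ in which $g_i$ and $h$ are uniformly positive definite and bounded in every $C^l$. Put $\sigma=(1+\lambda)s$. Then
$$g_{i,\lambda}=\frac{g_{ss}+\lambda^2h}{(1+\lambda)^2}\,d\sigma^2+\frac{2g_{sz}}{1+\lambda}\,d\sigma\,dz+g_{zz}\,dz^2,$$
where the coefficients are evaluated at $(\sigma/(1+\lambda),z)$. This metric is uniformly equivalent to $d\sigma^2+dz^2$, since $g_{i,\lambda}$ is uniformly equivalent to $(1+\lambda^2)ds^2+dz^2$. All derivatives of its coefficients in $(\sigma,z)$ are uniformly bounded. The claim follows.

\medskip
\textbf{STEP 2}. We show that the stretching does not lengthen the base.

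Let $\Phi_i:M_i\to X=Y/G$ be the map induced by $f_i$. Its level sets are the images of the fibres, so they are connected. The map $\Phi_i$ is $C$-Lipschitz for $g_i$, hence also for every $g_{i,\lambda}$.

By Proposition \ref{surj}, the horizontal lift of a vector $u\in TY$ can be corrected by a vertical vector of length at most $C|u|$ so that it lies in $\ker\eta_i$. The correction of least norm depends smoothly on the data. Thus a path of length $\ell$ in $Y$ lifts, from any initial point, to a path of length at most $C\ell$ tangent to $\ker\eta_i$. The projection of this lift to $M_i$ has the same length for all the metrics $g_{i,\lambda}$. Writing $d_{i,\lambda}$ for their distance functions, we get
\begin{equation}\label{lift}
d_{i,\lambda}\big(x,\Phi_i^{-1}(b)\big)\le C\,d_X\big(\Phi_i(x),b\big),\qquad x\in M_i,\ b\in X,
\end{equation}
with $C$ independent of $i$ and $\lambda$.

\medskip
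\textbf{STEP 3}. We choose $\lambda$.

Let $\Delta_i(\lambda)$ be the supremum of the $d_{i,\lambda}$-diameters of the level sets of $\Phi_i$. It is continuous in $\lambda$, and $\Delta_i(0)\le\delta_i$. By \eqref{lift},
\begin{equation}\label{diam}
\diam(g_{i,\lambda})\le C+\Delta_i(\lambda).
\end{equation}
For fixed $i$, the volume of $g_{i,\lambda}$ tends to infinity with $\lambda$. By Step 1 and Bishop's inequality, so does the diameter, and hence so does $\Delta_i(\lambda)$. For large $i$ we can therefore choose $\lambda_i$ with $\Delta_i(\lambda_i)=1$. Put $g_i'=g_{i,\lambda_i}$. By Step 1 and \eqref{diam}, this is a regular sequence. We may assume that it converges to an Alexandrov space $X'$.

\medskip
\textbf{STEP 4}. We show that $\dim X'\ge k+1$.

Choose $a_i\in X$ whose level set has $g_i'$-diameter at least $1/2$. We may assume that $a_i\to a$. By \eqref{lift}, there is a fixed ball $B$ about $a$ such that, for large $i$, every level set over $B$ has diameter at least $1/4$. Being connected, each of these level sets contains at least $1/(4r)$ points at mutual distance at least $r$.

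For small $r$, the ball $B$ contains at least $cr^{-k}$ points at mutual distance at least $Cr$, where $C$ is the Lipschitz constant of $\Phi_i$. Hence $(M_i,g_i')$ contains at least $cr^{-k-1}$ points at mutual distance at least $r$, and the same is then true of $X'$. The dimension of a compact Alexandrov space equals the growth exponent of its packing numbers \cite{BGP}. Thus $\dim X'\ge k+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Suppose the theorem is false. Then there is a sequence $(M_i,g_i)$ satisfying \eqref{class} such that the conclusion fails for $(M_i,g_i)$ with $C=i$. Run the Ricci flow for a short fixed time and multiply by a constant. By Shi's estimates \cite{Sh}, this gives a regular sequence of metrics which dominate the $g_i$.

Pass to a convergent subsequence, and apply Proposition \ref{stretch} at most $2n$ times. We obtain a regular sequence $g_i'\ge g_i$ whose limit has dimension $2n$. Its injectivity radii are bounded below, which is a contradiction for large $i$.
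\end{proof}

\section{Proof of Theorem \ref{main2} and \ref{main3}}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $g'$ be the metric given by Theorem \ref{main1}. By the Cheeger-Gromov compactness theorem \cite{Ch,Pe}, $(M,g')$ is diffeomorphic, by a $2$-bi-Lipschitz map, to a member of a finite list of Riemannian manifolds which depends only on $n$ and $D$. This proves part 1. It also shows that $H_*(M,\ZZ)$ is generated by smooth cycles of $g'$-volume at most $C(n,D)$. Since $g\le g'$, these cycles have $g$-volume at most $C(n,D)$.

For part 2, we may assume that $\beta$ is $g$-harmonic, since the harmonic representative minimizes the $L^2$ norm. The period of $\beta$ on one of the above cycles is a non-zero integer. Hence $\sup|\beta|_g\ge c(n,D)$. On the other hand, Bochner's formula gives $\Delta|\beta|\ge-C(n)|\beta|$ weakly. Moser iteration, with the volume-normalized Sobolev inequality of Gallot \cite{Ga}, then gives
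$$\sup|\beta|^2\le\frac{C(n,D)}{\Vol(g)}\int_M|\beta|^2\,dV_g .$$
This proves part 2.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\rho$ be the harmonic representative of $c_1$. It is a $(1,1)$-form with constant trace $n\,c_1\cdot[\oo]^{n-1}/[\oo]^n$, and
$$n(n-1)\,\rho^2\wedge\oo^{n-2}=\big((\operatorname{tr}_\oo\rho)^2-|\rho|^2\big)\,\oo^n .$$
So for $\epsilon\le1$ the mean value of $|\rho|^2$ is at most $C(n)\epsilon$. After rescaling the metric, the corollary follows from Theorem \ref{main2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Suppose the theorem fails for a sequence $(M_i,\oo_i,\lambda_i)$ with $\epsilon_i\to0$. The $\lambda_i$ are bounded, so we may assume that $\lambda_i\to\lambda$. Consider the flows
$$\frac{\partial\oo}{\partial t}=-Ric+\lambda\oo,\qquad \oo(0)=\oo_i,$$
and let $\mathcal E_i(t)$ be the mean value of $|Ric-\lambda\oo|^2$ at time $t$. Then $\mathcal E_i(0)\to0$.

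\medskip
\textbf{STEP 1}. We first smooth the metrics. There is $\tau>0$, independent of $i$, such that on $[0,\tau]$ the flows exist, have uniformly bounded curvature, and satisfy
$$e^{-\delta/2}\oo_i\le\oo_i(t)\le e^{\delta/2}\oo_i .$$
The tensor $E=Ric-\lambda\oo$ satisfies $(\partial_t-\Delta)|E|^2\le C|E|^2$, so $\mathcal E_i(\tau)\to0$. By Shi's estimates, the metrics $\oo_i(\tau)$ form a regular sequence. By \eqref{interp},
\begin{equation}\label{pinch}
\sup|Ric-\lambda\oo|\to0\qquad\text{at time }\tau .
\end{equation}

\medskip
\textbf{STEP 2}. Suppose that $\lambda<0$. By \eqref{pinch}, $c_1(M_i)<0$ for large $i$. The normalized flow then converges from any initial K\"ahler metric \cite{Cao,TZh}, so conclusion 2 holds.

Suppose that $\lambda>0$. Then $c_1(M_i)>0$ for large $i$. Since $c_1^n\ge1$ and the Ricci curvature is bounded, the volumes are bounded below. Hence the K\"ahler manifolds $(M_i,\lambda\oo_i(\tau))$ subconverge smoothly to a K\"ahler-Einstein manifold with Einstein constant $1$. If $[\oo_i]$ is proportional to $c_1$, then $a_i\oo_i(\tau)\in2\pi c_1$ for some $a_i\to\lambda$. This metric lies on the normalized flow starting at the corresponding multiple of $\oo_i$.

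By \cite[Theorem 1.1]{SW}, the normalized flow from any K\"ahler structure in $2\pi c_1$ which is smoothly close to a K\"ahler-Einstein one converges, modulo diffeomorphisms, to a K\"ahler-Einstein metric. So conclusion 3 holds.

\medskip
\textbf{STEP 3}. Suppose that $\lambda=0$. By \eqref{pinch} and Theorem \ref{main2}, $c_1(M_i)=0$ for large $i$. The flow then exists for all time \cite{Cao}. To keep it close to the initial metric, we use a continuity argument similar to the iteration in \cite{CL}.

Let $A$ be a bound for $|Rm|$ at time $\tau$. Let $[\tau,T_i)$ be the maximal interval on which
\begin{equation}\label{boot}
|Rm|<A+1,\qquad \mathcal E_i(t)<\mathcal E_i(\tau)+\epsilon_i,\qquad e^{-\delta/2}\oo_i(\tau)<\oo_i(t)<e^{\delta/2}\oo_i(\tau).
\end{equation}
On this interval all derivatives of the curvature are uniformly bounded, so $\sup|Ric|\to0$ by \eqref{interp}. The first non-zero eigenvalue of the Laplacian is at least some $c>0$ by the Li-Yau estimate \cite{LY}, which does not involve the volume.

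Since $c_1=0$, the volume is constant, $\int R=0$, and $\int R^2=\int|Ric|^2$. From $\partial_tR=\Delta R+|Ric|^2$ we get, for large $i$,
$$\frac d{dt}\int R^2=-2\int|\nabla R|^2+\int\big(2R|Ric|^2-R^3\big)\le-c\int R^2 .$$
Hence $\mathcal E_i(t)\le\mathcal E_i(\tau)e^{-c(t-\tau)}$. By \eqref{interp},
$$|Ric|+|\nabla^2Ric|\le C\,\mathcal E_i(\tau)^\kappa\, e^{-c\kappa(t-\tau)} .$$
Recall that $\partial_t\oo=-Ric$ and $\partial_tRm=\nabla^2Ric+Rm*Ric$. Integrating in time, we see that the metric and the norm of its curvature change by $o(1)$ on $[\tau,T_i)$. So for large $i$ none of the inequalities in \eqref{boot} can become an equality, and $T_i=\infty$. The exponential decay of $Ric$, together with the bounds on all derivatives, shows that the flow converges smoothly and exponentially to a Ricci-flat metric. Thus conclusion 1 holds.

In each case we have contradicted the choice of the sequence, and the proof is complete.
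\end{proof}

\begin{thebibliography}{CFG}
\bibitem[Bl]{Bl} A. Blanchard, Sur les vari\'et\'es analytiques complexes, Ann. Sci. \'Ecole Norm. Sup. 73 (1956).
\bibitem[BGP]{BGP} Yu. Burago, M. Gromov and G. Perelman, A. D. Alexandrov spaces with curvature bounded below, Russian Math. Surveys 47 (1992).
\bibitem[Cao]{Cao} H.-D. Cao, Deformation of K\"ahler metrics to K\"ahler-Einstein metrics on compact K\"ahler manifolds, Invent. Math. 81 (1985).
\bibitem[Ch]{Ch} J. Cheeger, Finiteness theorems for Riemannian manifolds, Amer. J. Math. 92 (1970).
\bibitem[CFG]{CFG} J. Cheeger, K. Fukaya and M. Gromov, Nilpotent structures and invariant metrics on collapsed manifolds, J. Amer. Math. Soc. 5 (1992).
\bibitem[CR]{CR} J. Cheeger and X. Rong, Existence of polarized F-structures on collapsed manifolds with bounded curvature and diameter, Geom. Funct. Anal. 6 (1996).
\bibitem[CL]{CL} X. X. Chen and H. Li, Stability of K\"ahler-Ricci flow, J. Geom. Anal. 20 (2010).
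\bibitem[Co]{Co} K. Corlette, Flat $G$-bundles with canonical metrics, J. Differential Geom. 28 (1988).
\bibitem[DL]{DL} J. Dai and G. Liu, Holomorphic functions, limits and deformation finiteness for noncollapsed K\"ahler manifolds, arXiv:2612.26793.
\bibitem[FR1]{FR1} F. Fang and X. Rong, Positive pinching, volume and second Betti number, Geom. Funct. Anal. 9 (1999).
\bibitem[FR2]{FR2} F. Fang and X. Rong, The second twisted Betti number and the convergence of collapsing Riemannian manifolds, Invent. Math. 150 (2002).
\bibitem[Fu]{Fu} K. Fukaya, A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters, J. Differential Geom. 28 (1988).
\bibitem[Ga]{Ga} S. Gallot, In\'egalit\'es isop\'erim\'etriques et analytiques sur les vari\'et\'es riemanniennes, Ast\'erisque 163--164 (1988).
\bibitem[LY]{LY} P. Li and S.-T. Yau, Estimates of eigenvalues of a compact Riemannian manifold, Proc. Sympos. Pure Math. 36 (1980).
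\bibitem[NT]{NT} A. Naber and G. Tian, Geometric structures of collapsing Riemannian manifolds II, arXiv:0906.4646.
\bibitem[No]{No} K. Nomizu, On the cohomology of compact homogeneous spaces of nilpotent Lie groups, Ann. of Math. 59 (1954).
\bibitem[On]{On} K. Ono, Equivariant projective imbedding theorem for symplectic manifolds, J. Fac. Sci. Univ. Tokyo 35 (1988).
\bibitem[Pe]{Pe} S. Peters, Convergence of Riemannian manifolds, Compositio Math. 62 (1987).
\bibitem[PT]{PT} A. Petrunin and W. Tuschmann, Diffeomorphism finiteness, positive pinching, and second homotopy, Geom. Funct. Anal. 9 (1999).
\bibitem[Ro]{Ro} X. Rong, Collapsed Riemannian manifolds with bounded sectional curvature, arXiv:math/0304267.
\bibitem[RY]{RY} X. Rong and X. Yao, Bounding topology via geometry, $A$-simple fundamental groups, Commun. Math. Res. 36 (2020).
\bibitem[Sh]{Sh} W.-X. Shi, Deforming the metric on complete Riemannian manifolds, J. Differential Geom. 30 (1989).
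\bibitem[Si]{Si} C. Simpson, Higgs bundles and local systems, Publ. Math. IH\'ES 75 (1992).
\bibitem[SW]{SW} S. Sun and Y. Wang, On the K\"ahler-Ricci flow near a K\"ahler-Einstein metric, arXiv:1004.2018.
\bibitem[TZh]{TZh} G. Tian and Z. Zhang, On the K\"ahler-Ricci flow on projective manifolds of general type, Chinese Ann. Math. Ser. B 27 (2006).
\bibitem[TZ]{TZ} G. Tian and X. Zhu, Perelman's $W$-functional and stability of K\"ahler-Ricci flow, preprint (2008).
\bibitem[Tu]{Tu} W. Tuschmann, Geometric diffeomorphism finiteness in low dimensions and homotopy group finiteness, arXiv:math/9908156.
\end{thebibliography}

\end{document}
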